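\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\theoremstyle{definition}
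\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\title[Powers of abelian varieties in positive characteristic]{Powers of abelian varieties, Jacobians and Pryms in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14H40, 14K02, 14G17, 11H06}

\begin{document}

\begin{abstract}
We show that for every prime $p$ there is an abelian variety over $\FF_p(t)$ no power of which is geometrically isogenous to a product of Jacobians and Prym varieties. Over global function fields we obtain absolutely simple examples in every dimension above a bound independent of $p$. They keep this property after multiplication by any abelian variety with potentially good reduction at one fixed place. The main ingredient is a theorem in the geometry of numbers whose constants do not depend on the power.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
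\tableofcontents

\section{Introduction}

\subsection{Background}
Katz and Oort asked whether there is an abelian variety over $\overline\QQ$ which is not isogenous to a Jacobian. Such varieties exist in every dimension $g\geq4$, by work of Chai--Oort \cite{CO} and Tsimerman \cite{Tsi}; see also Masser--Zannier \cite{MZ}. Shankar and Tsimerman \cite{ST} proved the same over $\overline{\FF_p(t)}$.

One can ask for an abelian variety $A$ such that \emph{no power} $A^m$ is isogenous to a Jacobian. Dimension counts do not answer this even when $A$ is generic, since the dimension $3mg-3$ of the Torelli locus grows with $m$. For generic complex $A$ the question is a case of the Coleman--Oort conjecture. De Gaay Fortman and Schreieder \cite{GS} settled it: no power of a very general complex principally polarized abelian variety of dimension at least $4$ is isogenous to a product of Jacobians. De Gaay Fortman and Shankar \cite{GSh} then treated the problem over $\overline{\QQ(t)}$. Both papers work in characteristic zero and draw on results of Lu and Zuo \cite{LZ} about families of complex curves. Here we solve the problem over function fields of positive characteristic.

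\subsection{Our results}
By a \emph{Prym variety} we mean the image of $1-\iota$ in the Jacobian of a smooth projective curve with an involution $\iota$. The involution may have any number of fixed points. Isogenies may be inseparable and need not respect polarizations.

\medskip
\noindent\textbf{Theorem A. (No power is isogenous to a Jacobian)}
There is an absolute constant $g_0$ with the following property. Let $k$ be an algebraically closed field of any characteristic, and let $g\geq g_0$. Then there are a function field $K$ in one variable over $k$, a place $v$ of $K$, and a principally polarized abelian variety $A/K$ of dimension $g$ with $\End(A_{\overline K})=\ZZ$, such that
\[
A^m\times B
\]
is not isogenous over $\overline K$ to a product of Jacobians and Prym varieties, for any $m\geq1$ and any abelian variety $B/\overline K$ with good reduction at all places above $v$.

\medskip
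This is Theorem~\ref{thm:exist}. The factor $B$ may be zero, or any constant abelian variety. It follows that for every $p$ some abelian variety over $\FF_p(t)$ itself has no power isogenous to such a product (Theorem~\ref{thm:rational}). The proof also applies to the generic principally polarized abelian variety of dimension $g\geq g_0$, in every characteristic.

The obstruction is a numerical invariant of Euclidean lattices. For a lattice $N$ with successive minima $\lambda_1,\dots,\lambda_d$, call $\df(N)=\log(\lambda_1\cdots\lambda_d/\covol N)$ its \emph{defect}. A polarized abelian variety over a valued field determines a lattice through its monodromy pairing. For Jacobians and Pryms this lattice has defect at most $4d$. If $A$ has large monodromy, the Galois conjugates of a single isogeny $A^m\times B\to P$ produce a whole orbit of lattices under an arithmetic group. The second result says that these lattices cannot all have small defect.

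\medskip
\noindent\textbf{Theorem B. (Large defect in every orbit)}
For every $C\geq1$ there is a nonzero Euclidean lattice $\Lambda$, with rational inner products, having the following property. Let $L$ be any nonzero Euclidean lattice, and let $N$ be any lattice commensurable with $L\otimes\Lambda$. Then there is $\gamma\in\SL(\Lambda)$ with $\gamma\equiv1\bmod12$ and
\[
\df\big((1\otimes\gamma)N\big)>C\rank N .
\]

\medskip
This is proved in \S\ref{sec:proofB}. The point is that $\Lambda$ is chosen before $L$ and $N$. The rank of $L$ will be the exponent $m$, and $N$ will record the isogeny.

\subsection{Related work and directions}
Short lattice vectors were used to distinguish complex Jacobians by Buser and Sarnak \cite{BS}. Their bound grows with the genus. The defect of a graph is bounded per dimension, which is what allows us to treat all powers at once. Maximal monodromy also plays a central role in \cite{ST}, and our construction of the base curve follows \cite[\S3]{ST}.

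Several standard ideas enter the proof of Theorem~B. The lattice $\Lambda$ is built from the real Clifford group, as the Barnes--Wall lattices are (see \cite{NRS}). Lemma~\ref{lem:split} is an energy decrement argument of the kind introduced by Frieze and Kannan \cite{FK}. The potential in Lemma~\ref{lem:flag} is related to the height functions of Eskin and Margulis \cite{EM}.

Our constant $g_0$ is effective but very large. We do not reach the range $4\leq g<g_0$, which \cite{GS} covers for Jacobians over $\mathbb C$. The method needs a place of bad reduction, so it says nothing about abelian varieties over $\overline\FF_p$.

\subsection{Structure of the paper}
Section~\ref{sec:back} recalls facts about lattices, uniformization and moduli. Section~\ref{sec:defect} bounds the defect of Jacobians and Pryms. Section~\ref{sec:lattice} proves Theorem~B and uses no algebraic geometry. Section~\ref{sec:main} deduces Theorem~A.

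\section{Notation and background}\label{sec:back}

\subsection{Lattices and Bessel families}
For a Euclidean lattice $N$ we write $\lambda_i(N)$ for the successive minima and $N^*$ for the dual lattice, and we put $\Theta(N)=\sum_{x\in N}e^{-\pi|x|^2}$. If a basis of $N$ has Gram--Schmidt lengths $r_1,\dots,r_d$, then
\begin{equation}\label{eq:theta}
\Theta(N)\leq\prod_i(1+1/r_i).
\end{equation}
To see this, sum over one coordinate at a time and use $\sum_{n\in\ZZ}e^{-\pi(nr+s)^2}\leq1+1/r$.

A finite family $(z_i)$ in a Euclidean space is \emph{$b$-Bessel} if $\sum_i\ip w{z_i}^2\leq b|w|^2$ for all $w$. Equivalently, $|\sum c_iz_i|^2\leq b\sum c_i^2$ for all scalars $c_i$. For such a family and any operator $S$,
\begin{equation}\label{eq:HS}
\sum_i|Sz_i|^2\leq b\|S\|_{HS}^2 ,
\end{equation}
where $\|\cdot\|_{HS}$ is the Hilbert--Schmidt norm. When sums over the index set are replaced by integrals against a measure $\nu$, we say \emph{$b$-Bessel for $\nu$}.

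\subsection{The lattice of an abelian variety}\label{sec:unif}
Let $P$ be an abelian variety over a complete, algebraically closed non-Archimedean field. Raynaud uniformization presents $P^{\mathrm{an}}$ as the quotient of a semi-abelian variety by a torsion-free discrete group of periods. Let $N(P)$ be the cocharacter group of the torus in this semi-abelian variety. We use the following standard facts; see \cite{BL}, \cite[Ch.~II--III]{FC}, \cite[Exp.~IX]{SGA7} and, for (U4), also \cite{BR}.
\begin{itemize}
\item[(U1)] $P\mapsto N(P)$ is an additive functor, and $N(P)=0$ if $P$ has good reduction.
\item[(U2)] For every $n\geq1$, restriction of cocharacters gives a functorial injection $N(P)/nN(P)\to\Hom(\mu_n,P)$. For $n$ prime to the characteristic, the image is isotropic for the Weil pairing of any polarization.
\item[(U3)] The valuation identifies the periods with a lattice in $N(P)\otimes\RR$. The monodromy pairing of a polarization therefore makes $N(P)$ a Euclidean lattice. The inner product is additive in the polarization. It is compatible with products, and with pullback along homomorphisms with finite kernel.
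\item[(U4)] Let $J$ be the Jacobian of a curve of genus at least $2$, whose stable reduction has dual graph $G$ with edge lengths $\ell_e$. Then $N(J)$ is the dual of $H_1(G,\ZZ)$ with the form $\sum_e\ell_ec_e^2$, compatibly with automorphisms of the curve.
\end{itemize}
The injection in (U2) is valid also when the characteristic divides $n$, because the $n$-torsion group scheme of the torus embeds in $P$.

\subsection{Monodromy and compactifications}\label{sec:moduli}
For a principally polarized abelian variety $A$ over a field $K$ of characteristic $p\geq0$, put
\[
T_\ell(A)=\Hom_{\overline K}(\mu_{\ell^\infty},A)
\]
for every prime $\ell$. The group $\Aut(\overline K/K)$ acts by conjugating morphisms. For $\ell\neq p$ this is a twist of the Tate module, and it is symplectic. If $p>0$ and $A$ is ordinary, then $T_p(A)$ is free of rank $\dim A$ over $\ZZ_p$. When $p=0$, all factors indexed by $p$ and all conditions of ordinarity are to be ignored.

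Let $k$ be algebraically closed of characteristic $p$, and let $n\in\{3,4\}$ be invertible in $k$. Let $\cA$ be the irreducible moduli space over $k$ of principally polarized abelian varieties of dimension $g$ with symplectic level $n$ structure. We need three results.
\begin{itemize}
\item[(M1)] The monodromy group of $\prod_\ell T_\ell$ over the ordinary locus of $\cA$ is
\[
\cG=\prod_{\ell\neq p}\ker\big(\Sp_{2g}(\ZZ_\ell)\to\Sp_{2g}(\ZZ_\ell/n)\big)\times\GL_g(\ZZ_p).
\]
See \cite[IV.6.8 and V.7]{FC} and \cite[\S2]{ST}.
\item[(M2)] Let $q$ be a nonzero positive semidefinite rational form on $\ZZ^g$. After refining the cone decomposition so that it contains the ray of $q$, there is a smooth projective toroidal compactification $\overline\cA$ with strict normal crossings boundary and a boundary divisor $\mathcal D_q$ belonging to this ray. At a discrete valuation centered on the open stratum of $\mathcal D_q$, the universal abelian variety is semistable, with character group $\ZZ^g/\operatorname{rad}q$ and monodromy pairing a positive multiple of $q$ \cite[IV.6.7 and V.5.8]{FC}. The prime-to-$p$ torsion is tamely ramified along the boundary \cite[\S2]{ST}.
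\item[(M3)] If a smooth curve $X\subset\overline\cA$ is cut out by successive hyperplane sections transversal to the boundary, then $\pi_1(X\cap\cA)$ surjects onto the tame fundamental group of $\cA$ \cite[Theorem 1.1]{EK}.
\end{itemize}

\section{The defect of Jacobians and Pryms}\label{sec:defect}

\subsection{The defect}
\begin{Definition}
The \emph{defect} of a Euclidean lattice $N$ of rank $d$ is
\[
\df(N)=\sum_{i=1}^d\log\lambda_i(N)-\log\covol N .
\]
\end{Definition}

\begin{Remark}\label{rem:def}
The defect is nonnegative and unchanged by scaling. The product of the successive minima is the least product of the lengths of $d$ independent lattice vectors. Hence the defect is subadditive under orthogonal sums. If $2N'\subseteq N\subseteq N'$, then $\df(N)\leq\df(N')+d\log2$.
\end{Remark}

\begin{Lemma}\label{lem:network}
Let $\partial$ be an integer matrix whose columns, indexed by a finite set $E$, have $\ell^1$-norm at most $2$. Give $M=\ZZ^E\cap\ker\partial$ the form $\sum_e\ell_ec_e^2$, where all $\ell_e>0$. If $M$ has rank $d$, then $\df(M^*)\leq3d$.
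\end{Lemma}

\begin{proof}
We first remove the rows of $\ell^1$-norm at most $2$. A zero row can be deleted. A row with one nonzero entry says $c_e=0$, and we delete it together with the column $e$. A row with two entries $\pm1$ says $c_{e'}=\pm c_e$. We delete it, eliminate $c_{e'}$, and replace $\ell_e$ by $\ell_e+\ell_{e'}$. The merged column again has norm at most $2$. These steps do not change the Euclidean lattice $M$. When they stop, there are at most $2|E|/3$ rows, so $|E|\leq3d$.

In the standard metric of $\RR^E$, the primitive lattice $M$ has the same covolume as $\ZZ^E\cap M^\perp$. By Hadamard's inequality this is at most the product of the $\ell^1$-norms of the rows. Since $x\leq e^{x/2}$, it is at most $e^{|E|}\leq e^{3d}$.

Let $m_S$, for $S\subseteq E$ of size $d$, be the maximal minors of a basis of $M$. We have shown that $\sum m_S^2\leq e^{6d}$. Among the sets with $m_S\neq0$, let $S_0$ maximize $\prod_{e\in S}\ell_e$. By the Cauchy--Binet formula, in the given metric,
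\[
(\covol M)^2=\sum_Sm_S^2\prod_{e\in S}\ell_e\leq e^{6d}\prod_{e\in S_0}\ell_e .
\]
The functionals $c\mapsto c_e$ with $e\in S_0$ are independent vectors of $M^*$, of lengths at most $\ell_e^{-1/2}$. The product of their lengths is therefore at most $e^{3d}\covol M^*$.
\end{proof}

\subsection{Jacobians and Pryms}
We polarize Jacobians by the theta divisor, Prym varieties by its restriction, and products by the product polarization.

\begin{Proposition}\label{prop:small}
Let $P$ be a product of Jacobians and Prym varieties over a complete, algebraically closed non-Archimedean field. Then $\df N(P)\leq4\rank N(P)$.
\end{Proposition}

\begin{proof}
By Remark~\ref{rem:def} we may treat the factors separately. Lattices of rank at most one have defect zero, so we may assume the curves have genus at least $2$. For a Jacobian $J$, apply (U4) and Lemma~\ref{lem:network} to the boundary matrix of the dual graph $G$.

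Now let $P=(1-\iota)J$. It is the reduced identity component of $\ker(1+\iota)$, so $N(P)$ is the anti-invariant part of $N(J)$. Bisect the edges of $G$ and orient each half towards the midpoint. Then $\iota$ preserves the orientation. An anti-invariant chain is determined by its coefficients on one edge from each free orbit. It is a cycle exactly when its boundary vanishes at one vertex from each free orbit. In these equations each variable has a column of $\ell^1$-norm at most $2$. Thus Lemma~\ref{lem:network} applies to the lattice $M^-$ of anti-invariant cycles, with weights $2\ell_e$.

Since $M^-$ is primitive in $H_1(G,\ZZ)$, its dual is the orthogonal projection $\frac12(1-\iota)N(J)$. Hence $2(M^-)^*\subseteq N(P)\subseteq(M^-)^*$, and Remark~\ref{rem:def} gives the bound with constant $3+\log2$.
\end{proof}

\section{Large defect in every orbit}\label{sec:lattice}

The proof of Theorem~B runs as follows. If all translates of $N$ have small defect, then for each of many reflections $R_u$ the lattice $N$ has many short vectors almost fixed by $R_u$. An entropy bound forces these vectors to be essentially sparse combinations of one common family. A fourth moment estimate shows that such combinations cannot be almost fixed by a typical $R_u$.

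\subsection{A family of reflections}\label{sec:clifford}
Let $h=4^j$, and index the coordinates of $\RR^h$ by $\FF_2^{2j}$. Let $H=h^{-1/2}((-1)^{x\cdot y})_{x,y}$. For a polynomial function $q\colon\FF_2^{2j}\to\FF_2$ of degree at most $2$, let $\Delta_q$ be the diagonal matrix with entries $(-1)^{q(x)}$.

These rational orthogonal matrices normalize the finite group generated by $-1$, the translations, and the multiplications by characters. That group spans the full matrix algebra, so its orthogonal centralizer is $\{\pm1\}$. Hence $H$ and the $\Delta_q$ generate a finite group, which preserves some lattice $\Lambda_1\subset\QQ^h$. Put
\[
\Lambda=\Lambda_1\oplus\sqrt2\,\Lambda_1\subset\RR^h\oplus\RR^h .
\]
Let $\cU$ be the family of matrices $u=\Delta_qH\Delta_{q'}$, indexed by all pairs $(q,q')$, and let $\EE_u$ denote the average over it. Define
\[
R_u(x',x'')=(u^Tx'',ux').
\]
This is a symmetric orthogonal involution of trace zero, and $\sqrt2R_u\Lambda\subseteq\Lambda$. For any Euclidean space $E$, we let operators on $\RR^{2h}$ act on $E\otimes\RR^{2h}$ through the second factor.

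\begin{Lemma}\label{lem:moment}
Let $x$ and $(x_\beta)$ be vectors of length at most $\kappa$ in $E\otimes\RR^{2h}$, with $(x_\beta)$ $b$-Bessel for $\nu$. Then
\[
\EE_u\int\ip{R_ux}{x_\beta}^4\,d\nu(\beta)\leq72\kappa^6b/h .
\]
\end{Lemma}

\begin{proof}
Given four distinct points of $\FF_2^{2j}$, some product of two affine functions is $1$ at the first and $0$ at the others. So the diagonal entries $\epsilon_x$ of a random $\Delta_q$ are $4$-wise independent, and $\EE(\sum c_x\epsilon_x)^4\leq3(\sum c_x^2)^2$.

For $y,z\in E\otimes\RR^h$ with components $y_s,z_r\in E$ we have
\[
\ip{uy}z=\sum_{r,s}\epsilon_r\epsilon'_sH_{rs}\ip{y_s}{z_r},\qquad
\sigma^2:=\EE_u\ip{uy}z^2\leq|y|^2|z|^2/h .
\]
Applying the fourth moment bound to both sets of signs, with Minkowski's inequality in between, gives $\EE_u\ip{uy}z^4\leq9\sigma^4$. Thus
\[
\EE_u\ip{uy}z^4\leq\frac{9\kappa^4}h\,\EE_u\ip{uy}z^2\qquad\text{if }|y|,|z|\leq\kappa,
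\]
and likewise for $u^T$. Now write $\ip{R_ux}{x_\beta}=\ip{ux'}{x_\beta''}+\ip{u^Tx''}{x_\beta'}$, use $(s+t)^4\leq8(s^4+t^4)$, and integrate using the Bessel bound.
\end{proof}

\subsection{An entropy bound}
In the next lemma $d$ is any positive number, and the dimension of the ambient space plays no role.

\begin{Lemma}\label{lem:entropy}
For $\kappa,b\geq1$ and $\varepsilon>0$ there is $\eta>0$ with the following property. Let $N'$ be a discrete subgroup of a Euclidean space with $\log\Theta(N')\leq\kappa d$. Let $\nu$ be a measure of total mass at most $d$ on a finite set, with point masses $\nu_\alpha\leq1$. Let $\psi_\alpha\in N'$ have length at most $\kappa$, and let $\Pi$ be an orthogonal projection such that $(\Pi\psi_\alpha)$ is $b$-Bessel for $\nu$. If vectors $w_\alpha$ of length at most $2$ satisfy
\[
\iint\ip{w_\alpha}{\Pi\psi_\beta}^4\,d\nu(\alpha)\,d\nu(\beta)\leq\eta d,
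\]
then $\int|\ip{w_\alpha}{\Pi\psi_\alpha}|\,d\nu(\alpha)\leq\varepsilon d$.
\end{Lemma}

\begin{proof}
Replace $w_\alpha$ by $\Pi w_\alpha$. Let $\Omega$ be the set of $\alpha$ with
\[
|\ip{w_\alpha}{\psi_\alpha}|\geq\varepsilon/2\qquad\text{and}\qquad\int\ip{w_\alpha}{\psi_\beta}^4d\nu(\beta)\leq\sqrt\eta .
\]
The second condition fails on a set of measure at most $\sqrt\eta\,d$. So it suffices to show that $\nu(\Omega)\leq\varepsilon d/(8\kappa)$ when $\eta$ is small.

For $0<\rho\leq1$ let the $\xi_\alpha$ be independent, each a difference of two independent Poisson variables of mean $\rho\nu_\alpha/2$. Put $S_\rho=\sum\xi_\alpha\psi_\alpha\in N'$. Write $\mathsf H$ for Shannon entropy and $\mathsf I$ for mutual information. Comparison with the distribution $e^{-\pi|x|^2}/\Theta(N')$ gives
\begin{equation}\label{eq:Hup}
\mathsf H(S_\rho)\leq\pi\EE|S_\rho|^2+\log\Theta(N')\leq5\kappa^2d .
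\end{equation}
For $\rho\leq1/2$ let $Y$ be the sum of $S_\rho$ and an independent copy. It has the law of $S_{2\rho}$. By independence of the $\xi_\alpha$,
\begin{equation}\label{eq:Hinc}
\mathsf H(S_{2\rho})-\mathsf H(S_\rho)=\mathsf I\big((\xi_\alpha)_\alpha;Y\big)\geq\sum_\alpha\mathsf I(\xi_\alpha;Y).
\end{equation}

Fix $\alpha\in\Omega$, and let $F$ be the event $|\ip{w_\alpha}Y|\geq\varepsilon/2$. The variable $Y-\xi_\alpha\psi_\alpha$ is symmetric and independent of $\xi_\alpha$. Hence $\PP(F\mid\xi_\alpha\neq0)\geq1/2$.

To bound $\PP(F)$, note that $\ip{w_\alpha}Y$ is a symmetric compound Poisson variable, with jumps $\pm\ip{w_\alpha}{\psi_\beta}$ of total intensity $2\rho\nu_\beta$. Put
\[
s=\frac\varepsilon{32b\rho},\qquad c=\frac{\varepsilon^2}{128b}.
\]
A jump of size greater than $1/s$ occurs with probability at most $2\rho s^4\sqrt\eta$. Since $\cosh x-1\leq x^2$ for $|x|\leq1$, the sum $X$ of the other jumps satisfies $\EE e^{sX}\leq e^{8b\rho s^2}$. By Markov's inequality,
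\[
\PP(F)\leq2e^{-c/\rho}+2\rho s^4\sqrt\eta\leq3e^{-c/\rho},
\]
provided $\eta$ is small in terms of $\rho,b,\varepsilon$.

The information $\mathsf I(\xi_\alpha;Y)$ is at least $\PP(\xi_\alpha\neq0)$ times the relative entropy of the law of $Y$ given $\xi_\alpha\neq0$ with respect to the law of $Y$. We bound this relative entropy from below using the event $F$, and we use $\PP(\xi_\alpha\neq0)\geq\rho\nu_\alpha/3$. For $\rho\leq c/8$ this gives
\[
\mathsf I(\xi_\alpha;Y)\geq\frac{\rho\nu_\alpha}3\Big(\frac12\log\frac1{\PP(F)}-\log2\Big)
\geq\frac{\nu_\alpha}3\Big(\frac c2-2\rho\Big)\geq\frac{c\,\nu_\alpha}{12}.
\]

Sum \eqref{eq:Hinc} over $J$ consecutive dyadic values of $\rho$ below $\min(1/2,c/8)$, taking $\eta$ small enough for all of them. By \eqref{eq:Hup} we get $Jc\,\nu(\Omega)/12\leq5\kappa^2d$. A choice of $J$ depending only on $\kappa,b,\varepsilon$ finishes the proof.
\end{proof}

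\subsection{A decomposition lemma}\label{sec:split}
Suppose that for each $u\in\cU$ we have a set $I_u$ with at most $d$ elements. The indices $\alpha,\beta$ now run over pairs $(u,i)$ with $i\in I_u$, and $\nu$ gives each pair the mass $1/|\cU|$. Thus $\int d\nu=\EE_u\sum_{i\in I_u}$. We call a family $(z_\alpha)$ \emph{fibrewise $b$-Bessel} if $(z_{u,i})_{i\in I_u}$ is $b$-Bessel for every $u$.

\begin{Lemma}\label{lem:split}
Let $\kappa,b\geq1$. Let $(x_\alpha)$ be $b$-Bessel for $\nu$, with $|x_\alpha|\leq\kappa$, and let $(y_{u,i})_{i\in I_u}$ be orthonormal for each $u$. For every integer $T\geq1$ we can write
\[
y_\alpha=r_\alpha+z_\alpha,\qquad z_\alpha=\int f(\alpha,\beta)\,x_\beta\,d\nu(\beta),
\]
so that the following hold.
\begin{itemize}
\item[(a)] $|r_\alpha|\leq1$ and $\iint\ip{r_\alpha}{x_\beta}^4d\nu\,d\nu\leq b\kappa^2d/T$.
\item[(b)] $|z_\alpha|\leq2$, and $(z_\alpha)$ is fibrewise $4^{T+1}$-Bessel.
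\item[(c)] $\int|f(\alpha,\beta)|\,d\nu(\beta)\leq T$ for all $\alpha$, and $\sum_{i\in I_u}|f((u,i),\beta)|\leq\kappa4^T$ for all $u,\beta$.
\item[(d)] If the space is an orthogonal sum and each $x_\beta$ lies in a single summand, then $z_\alpha$ lies in any summand containing $y_\alpha$.
\end{itemize}
\end{Lemma}

\begin{proof}
Put $\tau=1/(b\kappa^2)$ and $r^0_\alpha=y_\alpha$. Define recursively
\[
f_s(\alpha,\beta)=\tau\ip{r^s_\alpha}{x_\beta}^3,\qquad
r^{s+1}_\alpha=r^s_\alpha-\int f_s(\alpha,\beta)x_\beta\,d\nu(\beta).
\]
If $|r^s_\alpha|\leq1$, the squared length of the last integral is at most
\[
b\tau^2\int\ip{r^s_\alpha}{x_\beta}^6d\nu(\beta)\leq\tau\int\ip{r^s_\alpha}{x_\beta}^4d\nu(\beta).
\]
Expanding the square, we get
\begin{equation}\label{eq:decr}
|r^{s+1}_\alpha|^2\leq|r^s_\alpha|^2-\tau\int\ip{r^s_\alpha}{x_\beta}^4d\nu(\beta).
\end{equation}
In particular $|r^s_\alpha|\leq1$ for all $s$.

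We claim that $(r^s_\alpha)$ is fibrewise $4^s$-Bessel. This holds for $s=0$. If it holds for $s$, then
\begin{equation}\label{eq:schur}
\int|f_s(\alpha,\beta)|\,d\nu(\beta)\leq\frac1\kappa,\qquad
\sum_{i\in I_u}|f_s((u,i),\beta)|\leq\frac{\kappa4^s}b .
\end{equation}
By Schur's test, the kernel $f_s$ defines an operator $\ell^2(I_u)\to L^2(\nu)$ of squared norm at most $4^s/b$. So $(r^s_\alpha-r^{s+1}_\alpha)$ is fibrewise $4^s$-Bessel, and the claim follows for $s+1$.

Integrate \eqref{eq:decr} and sum over $0\leq s<T$. For some $s<T$ the family $r_\alpha=r^s_\alpha$ satisfies (a). Put $f=\sum_{s'<s}f_{s'}$. Then (b) follows from the claim, (c) from \eqref{eq:schur}, and (d) from the recursion.
\end{proof}

\subsection{Choosing a lattice in the orbit}
Fix $C\geq1$. Taking a suitable power of $3+2\sqrt2$, choose $D\geq8C$ with
\[
e^{\pm D}=n_1\pm n_2\sqrt2,\qquad n_1\equiv1,\quad n_2\equiv0\pmod{12}.
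\]
Let $\Gamma=\{\gamma\in\SL(\Lambda):\gamma\equiv1\bmod12\}$, with $\Lambda$ as in \S\ref{sec:clifford}. It contains the elements
\[
\gamma_u=\exp(-DR_u)=n_1-n_2\sqrt2R_u ,
\]
and $\gamma_u^{\pm1}$ has operator norm $e^D$. Let $N$ be commensurable with $L\otimes\Lambda$, put $V=N\otimes\RR$ and $d=\dim V>0$, and suppose that
\begin{equation}\label{eq:hyp}
\df(\gamma N)\leq Cd\qquad\text{for all }\gamma\in\Gamma .
\end{equation}
We will reach a contradiction when $h$ is large in terms of $C$ alone.

Put $a_i=\log\lambda_i(N)$. Choose independent vectors of $N$ realizing the minima, and let $e_1,\dots,e_d$ be their Gram--Schmidt orthonormalization. A basis of $N$ adapted to the same flag has Gram--Schmidt lengths $e^{a_i-\delta_i}$, where
\begin{equation}\label{eq:delta}
\delta_i\geq0,\qquad\sum_i\delta_i=\df(N)\leq Cd .
\end{equation}
For $t\in\RR$ let $V_t$ be the span of the vectors of $N$ of length at most $e^t$. It is also the span of the $e_i$ with $a_i\leq t$. Let $d_t$ be its dimension and $P_t$ the orthogonal projection onto it.

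\begin{Lemma}\label{lem:flag}
After replacing $N$ by a member of its $\Gamma$-orbit, we have for every $u\in\cU$
\[
\sum_{a_i>a_j}(a_i-a_j)\ip{R_ue_i}{e_j}^2\leq10Dd .
\]
\end{Lemma}

\begin{proof}
The orbit is finite, since all its members lie between $n(L\otimes\Lambda)$ and $n^{-1}(L\otimes\Lambda)$ for one integer $n$. Let $t_0$ exceed the logarithms of all successive minima of all its members. Put
\[
\varphi_N(t)=td_t-\log\covol(N\cap V_t),\qquad\Phi(N)=\int_{-\infty}^{t_0}\varphi_N(t)\,dt ,
\]
and choose $N$ in the orbit to minimize $\Phi$.

Let $\gamma=\gamma_u^{\pm1}$, and let $J_\gamma(t)$ be the logarithm of the factor by which $\gamma$ multiplies volume on $V_t$. Let $U_t$ be the span of the $x\in N$ with $|\gamma x|\leq e^t$. Then $V_{t-D}\subseteq U_t\subseteq V_{t+D}$. The space $V_{t+D}$ is spanned by vectors $x\in N$ with $|\gamma x|\leq e^{t+2D}$. Therefore
\[
\log\covol\gamma(N\cap V_{t+D})\leq\log\covol\gamma(N\cap U_t)+(t+2D)(d_{t+D}-\dim U_t),
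\]
which gives
\[
\varphi_{\gamma N}(t)\leq\varphi_N(t+D)-Dd_{t+D}+2D(d_{t+D}-d_{t-D})-J_\gamma(t+D).
\]
Integrate over $t\leq t_0$. For $t\geq t_0$ we have $\varphi_N(t)=td-\log\covol N$ and $J_\gamma(t)=0$. The first two terms on the right thus contribute $\Phi(N)+D\df(N)-D^2d/2$. The third contributes at most $4D^2d$. Since $\Phi(\gamma N)\geq\Phi(N)$,
\begin{equation}\label{eq:J}
\int_\RR J_\gamma(t)\,dt\leq(CD+4D^2)d\leq5D^2d .
\end{equation}

Let $s_1,\dots,s_{d_t}\in[-1,1]$ be the eigenvalues of $P_tR_uP_t$ on $V_t$. We have $\gamma_u^{\pm2}=\cosh2D\mp(\sinh2D)R_u$. By concavity of the logarithm and $\log\cosh2D\geq D$,
\begin{align*}
J_{\gamma_u}(t)+J_{\gamma_u^{-1}}(t)&=\frac12\sum_l\log\big(1+(1-s_l^2)\sinh^22D\big)\\
&\geq D\sum_l(1-s_l^2)=D\|(1-P_t)R_uP_t\|_{HS}^2 .
\end{align*}
The integral of $\|(1-P_t)R_uP_t\|_{HS}^2$ over $t$ is the sum in the statement. Now use \eqref{eq:J} for both signs.
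\end{proof}

\subsection{Proof of Theorem B}\label{sec:proofB}
We keep the assumption \eqref{eq:hyp} and take $N$ as in Lemma~\ref{lem:flag}. Put
\[
\kappa=e^D,\qquad\theta=e^{-D/2-1}-4e^{-D}>0,\qquad\varepsilon=\theta/24 .
\]
Every constant chosen below depends only on $C$.

\medskip
\noindent\emph{Step 1: almost fixed vectors.}
For each $u$, choose independent $v_{u,1},\dots,v_{u,d}\in N$ with $|\gamma_uv_{u,i}|=\lambda_i(\gamma_uN)$. Let $y_{u,1},\dots,y_{u,d}$ be the Gram--Schmidt orthonormalization of the $v_{u,i}$. The product of the numbers $\ip{y_{u,i}}{v_{u,i}}$ is at least $\covol N=\covol\gamma_uN$. So the $d$ numbers
\[
\log\big(\ip{y_{u,i}}{v_{u,i}}/\lambda_i(\gamma_uN)\big)
\]
have sum at least $-Cd$, and each is at most $D$. Let $I_u$ be the set of $i$ for which this number is at least $-D/2$. Then $|I_u|\geq(\frac13-\frac{2C}{3D})d\geq d/4$. We use the indices $\alpha=(u,i)$ and the measure $\nu$ of \S\ref{sec:split}.

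Put $t(\alpha)=\lceil\log\lambda_i(\gamma_uN)\rceil$ and $\psi_\alpha=e^{-t(\alpha)}v_\alpha$. Then $|\gamma_u\psi_\alpha|\leq1$. As $\gamma_u$ multiplies the $(-1)$-eigenspace of $R_u$ by $e^D$, we get
\begin{equation}\label{eq:psi}
|\psi_\alpha|\leq\kappa,\qquad\ip{y_\alpha}{\psi_\alpha}\geq e^{-D/2-1},\qquad|(1-R_u)\psi_\alpha|\leq2e^{-D}.
\end{equation}
Write $t=t(\alpha)$. The vectors $v_{u,1},\dots,v_{u,i}$ lie in $V_{t+D}$. A vector $x\in N$ with $|x|\leq e^{t-D-1}$ has $|\gamma_ux|<\lambda_i(\gamma_uN)$, so it lies in the span of $v_{u,1},\dots,v_{u,i-1}$. Hence
\begin{equation}\label{eq:band}
\psi_\alpha\in V_{t+D},\qquad y_\alpha\in V_{t+D}\cap V_{t-D-1}^\perp .
\end{equation}

\medskip
\noindent\emph{Step 2: separating the scales.}
Let $\mathbf V$ be the orthogonal sum of one copy of $V$ for each integer $t$ of the form $t(\alpha)$. Let $R_u$ act diagonally. From now on we regard $\psi_\alpha$ and $y_\alpha$ as vectors in the summand $t(\alpha)$. For $W\geq D+1$ put
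\[
Q_W=\bigoplus_t(P_{t+D}-P_{t-W}),\qquad
\mathbf N_W=Q_W\Big(\bigoplus_te^{-t}(N\cap V_{t+D})\Big).
\]
The group $\mathbf N_W$ is discrete and contains every $Q_W\psi_\alpha$. Its summand $t$ has Gram--Schmidt lengths $e^{a_i-\delta_i-t}$, where $t-W<a_i\leq t+D$. Each $i$ occurs for at most $W+D+1$ values of $t$. By \eqref{eq:theta} and \eqref{eq:delta},
\begin{equation}\label{eq:thetaW}
\log\Theta(\mathbf N_W)\leq(W+D+1)(1+W+C)\,d .
\end{equation}

The operator $\int Q_W\psi_\alpha\otimes Q_W\psi_\alpha\,d\nu(\alpha)$ is positive semidefinite, has trace at most $\kappa^2d$, and preserves the summands. For $b\geq1$ let $\Pi_{W,b}$ and $Z_{W,b}$ be its spectral projections for $(0,b]$ and $(b,\infty)$. Their images lie in that of $Q_W$, and
\[
Q_W\psi_\alpha=\Pi_{W,b}\psi_\alpha+Z_{W,b}\psi_\alpha .
\]
The family $(\Pi_{W,b}\psi_\alpha)$ is $b$-Bessel for $\nu$. By \eqref{eq:thetaW} and Lemma~\ref{lem:entropy}, there is $\eta(W,b)>0$, depending only on $C,W,b$, such that for vectors $|w_\alpha|\leq2$,
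\begin{equation}\label{eq:low}
\iint\ip{w_\alpha}{\Pi_{W,b}\psi_\beta}^4\leq\eta(W,b)\,d
\quad\Longrightarrow\quad
\int|\ip{w_\alpha}{\Pi_{W,b}\psi_\alpha}|\leq\varepsilon d .
\end{equation}
The projection $Z_{W,b}$ has rank at most $\kappa^2d/b$. So if $(w_\alpha)$ is fibrewise $b'$-Bessel, then \eqref{eq:HS} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:high}
\int|\ip{w_\alpha}{Z_{W,b}\psi_\alpha}|\leq\kappa^2\sqrt{b'/b}\;d .
\end{equation}

\medskip
\noindent\emph{Step 3: decomposing $y_\alpha$.}
Put $W_1=D+1$ and $b_1=\kappa^4/\varepsilon^2$, and write $\Pi_1,Z_1$ for the corresponding projections. Choose an integer $T\geq b_1\kappa^2/\eta(W_1,b_1)$. Apply Lemma~\ref{lem:split} with $x_\alpha=\Pi_1\psi_\alpha$ to obtain $y_\alpha=r_\alpha+z_\alpha$. By \eqref{eq:band} and part (d) of that lemma, all three vectors lie in the summand $t(\alpha)$ of the image of $Q_{W_1}$.

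For $\alpha=(u,i)$, the bounds \eqref{eq:psi} give
\[
\ip{r_\alpha}{\psi_\alpha}+\ip{R_uz_\alpha}{\psi_\alpha}
=\ip{y_\alpha}{\psi_\alpha}-\ip{z_\alpha}{(1-R_u)\psi_\alpha}\geq\theta .
\]
Since $\nu$ has mass at least $d/4$,
\begin{equation}\label{eq:lower}
\int\ip{r_\alpha}{\psi_\alpha}+\int\ip{R_uz_\alpha}{\psi_\alpha}\geq6\varepsilon d .
\end{equation}

We have $Z_1z_\alpha=0$, so
\[
\ip{r_\alpha}{\psi_\alpha}=\ip{r_\alpha}{\Pi_1\psi_\alpha}+\ip{y_\alpha}{Z_1\psi_\alpha}.
\]
Apply \eqref{eq:low} and Lemma~\ref{lem:split}(a) to the first term, and \eqref{eq:high} with $b'=1$ to the second. This shows that the first integral in \eqref{eq:lower} is at most $2\varepsilon d$. It remains to bound the second by $3\varepsilon d$.

\medskip
\noindent\emph{Step 4: the reflected vectors.}
For $W_2>W_1$ and $b_2\geq1$ still to be chosen, with projections $\Pi_2,Z_2$, write
\begin{equation}\label{eq:three}
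\psi_\alpha=P_{t(\alpha)-W_2}\psi_\alpha+Z_2\psi_\alpha+\Pi_2\psi_\alpha .
\end{equation}
We pair each term with $R_uz_\alpha$.

By \eqref{eq:HS}, Lemma~\ref{lem:split}(b) and Lemma~\ref{lem:flag},
\begin{align*}
\int|P_{t(\alpha)-W_2}R_uz_\alpha|^2
&\leq4^{T+1}\,\EE_u\sum_{t\in\ZZ}\|P_{t-W_2}R_u(P_{t+D}-P_{t-W_1})\|_{HS}^2\\
&\leq4^{T+1}(2D+2)\,\frac{10Dd}{W_2-W_1}.
\end{align*}
Indeed, an entry $\ip{R_ue_i}{e_j}$ occurs for at most $2D+2$ values of $t$, and only when $a_i-a_j>W_2-W_1$. By the Cauchy--Schwarz inequality, we can fix $W_2$ so that the first term of \eqref{eq:three} contributes at most $\varepsilon d$.

Next put $b_2=4^{T+1}\kappa^4/\varepsilon^2$. By \eqref{eq:high}, the second term contributes at most $\varepsilon d$.

For the third term, consider the seminorm $\|w\|=\big(\int\ip w{\Pi_2\psi_\beta}^4d\nu(\beta)\big)^{1/4}$. The triangle inequality, H\"older's inequality and the first bound of Lemma~\ref{lem:split}(c) give
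\[
\|R_uz_\alpha\|^4\leq T^3\int|f(\alpha,\beta)|\,\|R_ux_\beta\|^4\,d\nu(\beta).
\]
Sum over $i\in I_u$ using the second bound of Lemma~\ref{lem:split}(c), and average over $u$. For fixed $\beta$, neither $x_\beta$ nor the seminorm depends on the variable $u$ being averaged. So Lemma~\ref{lem:moment} applies in $\mathbf V$, and
\[
\int\|R_uz_\alpha\|^4d\nu(\alpha)\leq T^3\kappa4^T\int\EE_u\|R_ux_\beta\|^4d\nu(\beta)
\leq\frac{72\,T^34^T\kappa^7b_2}h\,d .
\]
None of the constants so far depends on $h$, $L$ or $N$. Choose $h=4^j\geq4$ so large that the right side is at most $\eta(W_2,b_2)d$. By \eqref{eq:low}, the third term of \eqref{eq:three} contributes at most $\varepsilon d$.

The left side of \eqref{eq:lower} is therefore at most $5\varepsilon d$, a contradiction. So \eqref{eq:hyp} fails for this $h$, whatever $L$ and $N$ are. \qed

\section{Abelian varieties with no power isogenous to a Jacobian}\label{sec:main}

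Fix the lattice $\Lambda$ constructed in the proof of Theorem~B for $C=4$, and put $g_0=\rank\Lambda\geq8$.

\subsection{A criterion at one place}
Let $K$ be a field of characteristic $p\geq0$ with a discrete valuation $v$. Fix an extension of $v$ to $\overline K$. For an abelian variety $P/\overline K$ we form $N(P)$ over the completion.

\begin{Theorem}\label{thm:criterion}
Let $A/K$ be a principally polarized abelian variety. Assume that
\begin{itemize}
\item[(i)] $N(A)$ is isometric to $\Lambda$ up to scaling;
\item[(ii)] the image of $\Aut(\overline K/K)$ in $\prod_\ell\GL(T_\ell(A))$ contains
\[
\prod_{\ell\neq p}\{s\in\Sp(T_\ell(A)):s\equiv1\bmod12\}\times\GL(T_p(A)).
\]
\end{itemize}
Then $\End(A_{\overline K})=\ZZ$. Moreover, if $m\geq1$ and $B/\overline K$ has good reduction at every extension of $v$, then $A^m\times B$ is not isogenous over $\overline K$ to a product of Jacobians and Prym varieties.
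\end{Theorem}

\begin{proof}
An endomorphism commutes with an open subgroup of $\Sp(T_\ell(A))$, so it acts as a scalar. Hence $\End(A_{\overline K})=\ZZ$.

Suppose that $\phi\colon A^m\times B\to P$ is an isogeny onto a product of Jacobians and Pryms, and let $n$ kill its kernel. By (U1), $N(A^m\times B)=N(A)^m$, and $\phi$ identifies $N(P)$ with a lattice $N_\phi$ between $N(A)^m$ and $n^{-1}N(A)^m$. By (U2) for $P$,
\begin{equation}\label{eq:Nphi}
N_\phi=\{\,y/n:\ y\in N(A)^m,\ \phi\circ y|_{\mu_n}=0\,\}.
\end{equation}
The morphisms $y|_{\mu_n}$ are defined over $\overline K$, so the condition in \eqref{eq:Nphi} is algebraic.

Pull the polarization of $P$ back to $A^m$. Since $\End(A_{\overline K})=\ZZ$, the result is $S\otimes\lambda_A$, where $\lambda_A$ is the polarization of $A$ and $S$ is a positive definite symmetric integer matrix. Let $L=(\ZZ^m,S)$. By (U3), $N(P)$ is isometric to $N_\phi$ with the inner product of $L\otimes N(A)$.

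Let $\gamma\in\SL(N(A))$ with $\gamma\equiv1\bmod12$. By (U2), $N(A)\otimes\ZZ_\ell$ is a direct summand of $T_\ell(A)$ for every $\ell$, and it is isotropic for $\ell\neq p$. For $\ell\neq p$, extend $\gamma$ to a symplectic automorphism: use its inverse transpose on a dual isotropic summand, and the identity on the orthogonal complement of the two summands. This extension is $\equiv1\bmod12$. For $\ell=p$, extend $\gamma$ by the identity on a complement. By (ii) there is $\sigma\in\Aut(\overline K/K)$ with
\[
(y|_{\mu_n})^\sigma=(\gamma y)|_{\mu_n}\qquad\text{for all }y\in N(A).
\]

Consider the conjugate isogeny $\phi^\sigma\colon A^m\times B^\sigma\to P^\sigma$. The variety $B^\sigma$ has good reduction at our fixed valuation, and $P^\sigma$ is again a product of Jacobians and Pryms. The polarization $S\otimes\lambda_A$ is defined over $K$, so $\phi^\sigma$ gives the same matrix $S$. Formula \eqref{eq:Nphi} shows that
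\[
N_{\phi^\sigma}=(1\otimes\gamma)N_\phi .
\]
By Proposition~\ref{prop:small}, this lattice has defect at most four times its rank. As $\gamma$ was arbitrary, this contradicts (i) and Theorem~B.
\end{proof}

\subsection{Existence over function fields}
\begin{Theorem}\label{thm:exist}
Let $k$ be algebraically closed and $g\geq g_0$. The hypotheses of Theorem~\ref{thm:criterion} hold, for a suitable $v$, for
\begin{itemize}
\item[(a)] the generic principally polarized abelian variety of dimension $g$, over $k(\cA)$;
\item[(b)] some abelian variety of dimension $g$ over a function field in one variable over $k$.
\end{itemize}
In particular, Theorem~A holds.
\end{Theorem}

\begin{proof}
Choose a surjection $\ZZ^g\to\Lambda^*$, and let $q$ be the pullback of the form on $\Lambda^*$. Take $\overline\cA$ and $\mathcal D_q$ as in (M2). At a valuation centered on the open stratum of $\mathcal D_q$, the character lattice is $\Lambda^*$ up to scaling. The polarization is principal, so the cocharacter lattice is $\Lambda$ up to scaling. Together with (M1) this proves (a), with $v$ the valuation of $\mathcal D_q$.

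For (b), let $X\subset\overline\cA$ be a general linear section of dimension one. It is smooth and connected, meets the ordinary locus, and meets the open stratum of $\mathcal D_q$ at some point $v$. Let $K=k(X)$, and let $A$ be the restriction of the universal abelian variety. Then (i) holds.

Write $\cG=\cG_n\times\cG'\times\GL_g(\ZZ_p)$, where $\cG_n$ is the factor at the prime dividing $n$ and $\cG'$ is the product of the other symplectic factors. Let $\mathcal H\subseteq\cG$ be the Galois image of $K$. By (M2) and (M3), $\mathcal H$ surjects onto $\cG_n\times\cG'$. This finishes the proof if $p=0$.

Suppose $p>0$. The group $\cG''=\cG_n\times\GL_g(\ZZ_p)$ has an open normal subgroup which is a product of a finitely generated pro-$\ell$ group and a finitely generated pro-$p$ group. So its Frattini subgroup is open. By (M1), the Frattini quotient defines a connected finite \'etale cover of the ordinary locus. By Bertini's irreducibility theorem \cite[Th\'eor\`eme 6.3]{Jou}, this cover stays connected over a general $X$. Hence $\mathcal H$ surjects onto $\cG''$.

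The finite simple quotients of $\cG'$ are groups $\mathrm{PSp}_{2g}(\FF_\ell)$ with $\ell\neq p$. Those of $\cG''$ are cyclic or $\mathrm{PSL}_g(\FF_p)$. Thus $\cG'$ and $\cG''$ have no common nontrivial quotient, and Goursat's lemma gives $\mathcal H=\cG$. Since $n$ divides $12$, condition (ii) holds.
\end{proof}

\subsection{Descent to the rational function field}
\begin{Theorem}\label{thm:rational}
For every prime $p$ there is an abelian variety over $\FF_p(t)$ no positive power of which is isogenous over $\overline{\FF_p(t)}$ to a product of Jacobians and Prym varieties.
\end{Theorem}

\begin{proof}
Apply Theorem~\ref{thm:exist}(b) with $k=\overline\FF_p$. The variety $A$ descends to a global function field $K_0$ with constant field $\FF_q$, and we may assume that $v$ has residue field $\FF_q$. Let $c$ generate $\FF_q$ over $\FF_p$. By weak approximation there is $t\in K_0$ such that $t-c$ is a uniformizer at $v$ and $t$ has a pole at every other place of bad reduction of $A$. Then $K_0/\FF_p(t)$ is finite and separable, and its local degree at $v$ is one. At the other places of $K_0$ above the restriction of $v$ to $\FF_p(t)$, the variety $A$ has good reduction.

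Let $A'$ be the Weil restriction of $A$ to $\FF_p(t)$. Over the algebraic closure, $A'=A\times B$ with $B=\prod_{\tau\neq\mathrm{id}}A^\tau$, where $\tau$ runs over the embeddings of $K_0$ over $\FF_p(t)$. Let $\bar v$ be any extension of $v$. Since the local degree is one, $\bar v\circ\tau\neq v$ for $\tau\neq\mathrm{id}$. So $B$ has good reduction at $\bar v$. Theorem~\ref{thm:criterion} now applies to $(A')^m=A^m\times B^m$ for every $m\geq1$.
\end{proof}

\end{document}
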